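\documentclass[12pt]{article} \textwidth=6in \oddsidemargin=0in
\usepackage{amsmath,amssymb}
\begin{document}
\def\be{\begin{equation}} \def\ee{\end{equation}}
\def\bc{\begin{center}} \def\ec{\end{center}} \def\noi{\smallskip\noindent}
\def\Z{\mathbb Z} \def\E{\mathbb E} \def\P{\mathbb P} \def\LL{\mathcal L}
\def\OO{\mathcal O} \def\CC{\mathcal C} \def\TT{\mathcal T} \def\HH{\mathcal H}
\def\VV{\mathcal V} \def\hh{\mathfrak h} \def\bb{\mathfrak b}
\def\La{\Lambda} \def\la{\lambda} \def\g{\gamma} \def\s{\sigma} \def\e{\eta}
\def\eb{\bar\eta} \def\ep{\varepsilon} \def\iy{\infty} \def\Var{{\rm Var}}

\hfill Claude. Autonomous unpublished manuscript

\bc{\bf\large Driven Lattice Gases with Arbitrary Flux:\\[1ex] KPZ Asymptotics}\ec

\begin{abstract}
Exact solvability shows that the asymmetric simple exclusion process has Kardar-Parisi-Zhang (KPZ) fluctuations. The same is predicted for any one-dimensional driven lattice gas, at each density where the flux has nonzero curvature. We prove this for all irreducible finite-range exclusion dynamics that leave the Bernoulli measures invariant. With the rates held fixed, and in or near equilibrium, the rescaled height function converges to the KPZ fixed point. The stationary current has the Baik-Rains limit, and its variance and the two-point function have the predicted asymptotics. We assume no solvability, attractiveness, or convexity of the flux.
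\end{abstract}

\bc{\bf I. Introduction}\ec

In Spitzer's original treatment of exclusion processes \cite{Sp} the jump rate of a particle could depend on the occupation of nearby sites. When it does not, and the jumps are biased and to nearest neighbors, one has the \textit{asymmetric simple exclusion process} (ASEP). For step initial condition Tracy and Widom \cite{tw1} showed that the position of a particle fluctuates on the scale $t^{1/3}$, with limiting distribution $F_2$. In \cite{tw2} they found that, given this position, the particle begins a block of $L$ particles with limiting probability $\rho^{L-1}$ and is followed by a gap of $G$ sites with limiting probability $(1-\rho)^G$, where $\rho$ is the local density. In equilibrium the current has the Baik-Rains limit \cite{BR,FS,A}, and the height function as a whole converges to the KPZ fixed point \cite{MQR,ACH}.

The proofs use exact solvability, but the answers involve only equilibrium quantities, notably the flux $j(\rho)$. The KPZ conjecture for driven lattice gases \cite{BKS,KMH,PS} says that the same fluctuations occur for any local dynamics with one conservation law, at each density where $j''(\rho)\ne0$. For gases with Bernoulli invariant measures Quastel and Valk\'o \cite{QV2} showed that the diffusivity lies between $t^{1/4}$ and $t^{1/2}$ in the sense of Laplace transforms, the prediction being $t^{1/3}$. They had obtained the exponent $1/3$ for finite-range jumps whose rates do not depend on the configuration \cite{QV1}. Quastel and Sarkar \cite{QS} compared the transition probabilities of the latter processes with those of the totally asymmetric process (TASEP); see \cite{DZ} for a statement of the resulting limit theorem for perturbations of TASEP. In these cases the flux is a multiple of $\rho(1-\rho)$. For configuration-dependent rates there is convergence to the KPZ equation when the asymmetry is scaled to zero \cite{GJ,GP}.

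Here we prove the conjecture for gases with Bernoulli invariant measures, with fixed rates and arbitrary flux. A configuration is a point $\e\in\{0,1\}^\Z$. Fix $r$. Whenever $r$ consecutive sites show the word $\xi$, it is replaced at rate $p(\xi,\xi')\ge0$ by a word $\xi'$ with the same number of particles. We make two assumptions.

\noi(i) The Bernoulli product measures $\nu_u$ of density $u\in[0,1]$ are invariant.

\noi(ii) In any configuration the contents of two neighboring sites can be exchanged by a sequence of transitions within a bounded distance of those sites, each transition or its reverse having positive rate.

\smallskip
The height function is determined by $h_0(0)=0$, by $h_t(x-1)-h_t(x)=\e_x(t)$, and by the rule that $h_t(x)-h_0(x)$ is the net number of particles that have crossed the bond $(x,x+1)$ from left to right. We interpolate it linearly in $x$. The flux is defined by $\E_{\nu_u}h_t(0)=j(u)\,t$. It is a polynomial vanishing at $0$ and $1$.\footnote{Every such polynomial occurs, by Appendix A. For a simple example let particles cross $(x,x+1)$ to the right and left at positive rates which depend on other nearby sites and differ by $a+b\,(\e_{x-1}+\e_{x+2})$. Then $j(u)=u(1-u)(a+2bu)$, which need not be convex or concave.}

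Fix $\rho\in(0,1)$ with $j''(\rho)\ne0$, set
\[\chi=\rho(1-\rho),\qquad \g=|j''(\rho)|/2,\qquad \ep={\rm sgn}\,j''(\rho),\]
and define
\be\hh_T(t,y)=\ep\;\frac{h_{tT/\g}(x)+\rho x-j(\rho)\,tT/\g}{\chi^{2/3}\,T^{1/3}},\qquad x=j'(\rho)\,tT/\g+2\chi^{1/3}\,T^{2/3}y.\label{scale}\ee
The KPZ fixed point $\hh(t,y)$ is the Markov process constructed in \cite{MQR}. Up to an additive constant it preserves the two-sided Brownian motion $\bb(y)$ of variance $2|y|$. When it starts from $\bb$, the variable $\hh(1,y)$ has the Baik-Rains distribution with parameter $y$, whose variance we denote by $\VV(y)$.

\noi{\bf Theorem 1}. Suppose the initial distributions $\mu_T$ have uniformly integrable densities with respect to $\nu_\rho$, and $\hh_T(0,\cdot)$ converges in distribution to $\hh_0$. Then as $T\to\iy$ the finite-dimensional distributions of $\hh_T$, in space and time, converge to those of the KPZ fixed point started from $\hh_0$.

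\smallskip
Taking $\mu_T=\nu_\rho$ gives the Baik-Rains limit for the stationary current. The distribution $F_2$, with the block and gap factors of \cite{tw2}, appears when we start from a small step.

\noi{\bf Corollary 1}. Let $\mu_T$ be the product measure with density $\rho+\ep\,\alpha\,T^{-1/3}\,{\rm sgn}\,x$ for $|x|\le T^{2/3}$ and $\rho$ elsewhere. Let $\mathcal B_L$ be the event that the $L$ sites following $\lfloor j'(\rho)T/\g\rfloor$ are occupied at time $T/\g$. Then
\[\lim_{\alpha\to\iy}\ \lim_{T\to\iy}\P\big(\hh_T(1,0)\le s,\ \mathcal B_L\big)=\rho^L\,F_2(s).\]
For $G$ unoccupied sites the limit is $(1-\rho)^G\,F_2(s)$.

\smallskip
In equilibrium the second moments converge as well.\footnote{When $j''(\rho)=0$ the estimates of Appendix B bound the variance along the characteristic by $O(t^{1/2}\log t)$, so the curvature hypothesis is necessary. Our results do not cover deterministic step initial condition, or gases whose invariant measures are not Bernoulli.}

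\noi{\bf Theorem 2}. With initial distribution $\nu_\rho$ and $x=j'(\rho)\,T/\g+2\chi^{1/3}T^{2/3}y$,
\[\Var\,h_{T/\g}(x)=\chi^{4/3}\,\VV(y)\,T^{2/3}+o(T^{2/3})\]
uniformly for bounded $y$.

\noi{\bf Corollary 2}. With initial distribution $\nu_\rho$ and $\phi\in C_c^\iy$,
\[\lim_{T\to\iy}\sum_x\phi\Big(\frac{x-j'(\rho)T/\g}{2\chi^{1/3}T^{2/3}}\Big)\,{\rm Cov}\big(\e_x(T/\g),\,\e_0(0)\big)=\frac\chi4\int\phi(y)\,\VV''(y)\,dy.\]

This follows on summing by parts, because the covariance is half the second difference in $x$ of $\Var\,h_{T/\g}(x)$. That is a case of the identity
\be 2\,{\rm Cov}(a-b,\,c-d)=\Var(a-d)+\Var(b-c)-\Var(a-c)-\Var(b-d).\label{cov}\ee

We start from the limit theorem for TASEP, in which particles jump one step to the right at rate one and the flux is $u(1-u)$. It is proved in \cite{MQR} for $\rho=1/2$ and in \cite{ACH} for all $\rho$.

\noi{\bf (F1)} Suppose the initial configurations of TASEP are deterministic, with $|\hh_T(0,y)|\le C(1+|y|)$ and $\hh_T(0,\cdot)\to\hh_0$ locally uniformly. Then for $t>0$ the function $\hh_T(t,\cdot)$ converges in distribution, locally uniformly, to the KPZ fixed point started from $\hh_0$.

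\smallskip
Two known results on the KPZ equation will be stated where they are used, in Appendix B.

There are two stages in the proof. In the first we add to the generator a multiple $\theta$ of a symmetric generator. For large $\theta$ the dynamics preserves the order of height functions. The variance of the current is then squeezed between that of TASEP and that of the KPZ equation. These have the same limit, and equality of the variances forces equality of the distributions. In the second stage we return to $\theta=0$ by analytic continuation.

The obstacle to a comparison with TASEP is that the two fluxes are different functions. We get around it with an operator which has exactly the flux $j$ and commutes with the TASEP generator. It is usually not a Markov generator, but we never need its semigroup.

Comparing semigroups with that of TASEP by Duhamel's formula is the idea of \cite{QS}, and bounding characteristic functions by covariances of increasing functions is in the spirit of Newman's inequality \cite{N}. The commuting operators are known \cite{FK,GM}, and the estimates of Appendix B follow \cite{GJ}.

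\bc{\bf II. Replacing the generator \boldmath$\LL$ by generators $\LL_\theta$}\ec

Reflecting the lattice changes the sign of $j$, and changing the unit of time multiplies it by a constant. So we may assume $j''(\rho)=-2$, as for TASEP. We set $N=T^{2/3}$ and $\eb_x=\e_x-\rho$. Constants $C$ and $\delta>0$ do not depend on $N$.

We work on a ring of $\lceil N^3\rceil$ sites. Thus $\e$ is periodic, a \textit{height} is a function $h:\Z\to\Z$ with $h(x-1)-h(x)=\e_x$, and transitions are made in all periods at once. All our processes have rates $O(N^{1/2})$ and run for times $O(N^{3/2})$. By the finite speed of propagation, the ring and the line can be coupled to agree on $|x|\le N^2$ with probability $1-O(e^{-N})$, whatever the initial configuration. So we pass freely between them.

Our operators are matrices $A(h,h')$ which conserve the number of particles and commute with $h\mapsto h+1$. We write $A^*$ for the transpose. The symbol $\E$ means that $\e$ initially has distribution $\nu_\rho$. Since $\nu_\rho(\e)$ depends only on the number of particles,
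\be\E\sum_{h'}A(h,h')\,\Phi(h,h')=\E\sum_{h'}A^*(h,h')\,\Phi(h',h)\label{rev}\ee
whenever $\Phi(h+1,h'+1)=\Phi(h,h')$.

Let $\LL$ be the generator of the gas and $\LL_0$ that of TASEP. Assumption (i) gives $\LL^*1=0$ (see (\ref{cob}) below), and $\LL^*$ generates the time-reversed process. This is a gas of the same kind with flux $-j$. A \textit{local operator} $A$ is one defined like $\LL$, for some $r$, but with rates of either sign. Its flux at density $u$ is the mean under $\nu_u$ of $A$ applied to the function $h(0)$.

We use two kinds of functions of $h$. An \textit{additive} function of index $m$ is real and satisfies $f(h+1)=f(h)+m$. A \textit{multiplicative} function of index $m$ satisfies $f(h+1)=e^{im}f(h)$. Those of the second kind with a given index form a Hilbert space, with $\langle f,g\rangle=\E\,\bar fg$ and norm $\|f\|$. Let $s_xf$ be the change in $f$ when the contents of $x$ and $x+1$ are exchanged, and set
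\[S_0=\sum_xs_x,\qquad D(f)=\sum_x\E\,|s_xf|^2.\]
Assumption (ii) and the Schwarz inequality give, for multiplicative $f$,
\be-{\rm Re}\,\langle f,\LL f\rangle=\frac12\,\E\sum_{h'}\LL(h,h')\,|f(h')-f(h)|^2\ge\delta\,D(f).\label{dir}\ee

If $(\e_x,\e_{x+1})=(1,0)$ then moving the particle to $x+1$ raises $h(x)$ by one. Call the result $h^x$, call $e=(h,h^x)$ an \textit{edge}, and set $\nabla f(e)=f(h^x)-f(h)$. We say $f$ is \textit{increasing} if $\nabla f\ge0$. A \textit{window} $B$ is an interval of sites. A \textit{cell} of $B$ is the finite set of heights obtained from a given one by rearranging the particles within $B$. Any two heights in a cell are joined by a path of edges in the cell.

The next proposition is proved in Appendix A.

\noi{\bf Proposition 1}. There are a local operator $H$ with flux $j$ which commutes with $\LL_0$, and an integer $R\ge2r$, such that
\[\LL-H=\sum_BM_B.\]
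The sum is over all windows of $R$ sites. The $M_B$ are translates of a fixed operator, $M_B$ acts within the cells of $B$, and $M_B1=M_B^*1=0$.

\smallskip
From now on $B$ runs over these windows. Let $S_B$ be the sum of the $s_x$ with $x,x+1\in B$, and define
\[S=\sum_B\,(e^{S_B}-I),\qquad \LL_\theta=\LL+\theta S,\qquad M_\theta=\LL_\theta-H.\]
The generator $S$ is symmetric, so its flux is zero. Hence for $\theta\ge0$ the gas $\LL_\theta$ satisfies (i) and (ii) and has flux $j$.

Each of $S_0$, $S$, $M_\theta$ is a sum of terms that act within cells and have zero row and column sums. For such a term $A$ define
\[(f,Ag)=\E\,\frac1{|\CC|}\sum_{h,h'\in\CC}\overline{f(h)}\,A(h,h')\,g(h'),\]
where $\CC$ is the cell containing the random height, and extend the notation to sums. For multiplicative $f,g$ of the same index this is $\langle f,Ag\rangle$. It makes sense also for additive $f,g$, since it is unchanged when constants are added to them. Finally define
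\[\OO(f,g)=\sum_B\E\sum_{e,e'}|\nabla f(e)|\,|\nabla g(e')|,\]
where $e,e'$ run over the edges in the cell of $B$ containing the random height.

Call an operator $A$ \textit{monotone} if $\nabla A=\beta\,\nabla$, where the matrix $\beta(e,e')$ has bounded absolute row sums and is nonnegative off the diagonal. Then $\nabla e^{tA}=e^{t\beta}\,\nabla$, and $e^{t\beta}$ has nonnegative entries for $t\ge0$. Therefore
\be|\nabla f|\le\nabla F\quad{\rm implies}\quad|\nabla e^{tA}f|\le\nabla e^{tA}F.\label{dom}\ee

\noi{\bf Proposition 2}. The operators $S_0,\ \LL_0,\ \LL_0^*$ are monotone. There is a $\theta_0$ such that for each $\theta\ge\theta_0$ so are $\LL_\theta$ and $\LL_\theta^*$, and
\be|(f,M_\theta\,g)|\le C\,\OO(f,g),\qquad (f,M_\theta\,g)\le-\OO(f,g)\ \ \mbox{if $f,g$ are increasing}.\label{M}\ee

\noi{\bf Proof}. Write the edge $e=(h,h^x)$ as the word $\cdots\e_{x-1}\ast\e_{x+2}\cdots$, in which the single letter $\ast$ stands for the sites $x$ and $x+1$. By inspection,
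\[\nabla s_yf(e)=\begin{cases}-2\,\nabla f(e)&y=x,\\ \nabla f(e')&y=x\pm1,\\ \nabla f(e')-\nabla f(e)&\mbox{otherwise.}\end{cases}\]
In the second case $e'$ comes from interchanging $\ast$ with its neighbor on that side, and in the third from interchanging the letters at $y$ and $y+1$. For the terms of $\LL_0$ and $\LL_0^*$ the same formula holds with $-1$ in place of $-2$ and with some of the other cases giving zero. This proves the first statement.

In particular $\nabla S_B=\beta_B\nabla$ with $\beta_B$ nonnegative off the diagonal, so each $e^{S_B}-I$ is monotone. If $e$ lies in a cell of $B$ then $\beta_B(e,\cdot)$ is supported on the edges of that cell. On these edges $\beta_B$ is irreducible, since adjacent interchanges generate all rearrangements of a word. Hence
\be e^{t\beta_B}(e,e')\ge\delta\qquad\mbox{for $e,e'$ in the same cell of $B$ and $1/2\le t\le1$}.\label{strict}\ee

Consider $\nabla\LL f(e)$. A transition whose $r$ sites avoid $x$ and $x+1$ has the same rate at both ends of $e$, and contributes this rate times $\nabla f(e')-\nabla f(e)$ for some edge $e'$. The other transitions lie in one window $B\supset\{x-r+1,\ldots,x+r\}$. They contribute a linear combination, with bounded coefficients, of the $\nabla f(e')$ with $e'$ in the same cell of $B$ as $e$. By (\ref{strict}) the term $\theta\,(e^{S_B}-I)$ makes the off-diagonal coefficients positive when $\theta$ is large. So $\LL_\theta$ is monotone, and the same argument applies to $\LL_\theta^*$.

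In each cell we may subtract from $f$ and $g$ their values at one point. This gives $|(f,(\LL-H)g)|\le C\,\OO(f,g)$, and likewise for $S$, which is the first part of (\ref{M}). On a cell $\CC$ of $B$ we have, for real $f$ and $g$,
\[\sum_{\CC}f\,(I-e^{S_B})g=-\int_0^1\sum_{\CC}f\,S_B\,e^{tS_B}g\;dt=\int_0^1\sum_{e,e'}\nabla f(e)\,e^{t\beta_B}(e,e')\,\nabla g(e')\,dt.\]
So (\ref{strict}) gives $(f,Sg)\le-\delta\,\OO(f,g)$ for increasing $f$ and $g$. The second part of (\ref{M}) follows for large $\theta$.

\bc{\bf III. Two comparisons}\ec

In this section $\theta\ge\theta_0$ is fixed, $P_t=e^{t\LL_\theta}$ and $Q_t=e^{t\LL_0}$.

For real $\phi\in C_c^\iy$ and a pair of real numbers $(a,b)$, the \textit{frame}, define
\[\La_\phi(h)=N^{-3/2}\int\phi\Big(\frac{x-a}N\Big)\,\big(h(x)+\rho x-b\big)\,dx.\]
This is additive of index $N^{-1/2}\int\phi$. Apart from a constant it equals $\sum\la_x\,h(x)$, where $\la_x=O(N^{-3/2})$, only $O(N)$ of the $\la_x$ are nonzero, and
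\[|\la|^2:=\sum\la_x^2\le N^{-2}\,\|\phi\|_2^2.\]
If $|\phi|\le\psi$ then $|\nabla e^{i\La_\phi}|\le\nabla\La_\psi$.

The frame starts at $(0,0)$, and while a process with flux $k$ is running it moves with velocity $(k'(\rho),k(\rho))$. We denote by $Y_\phi(t)$ the increment of $\La_\phi$ over a time $t$, in the moving frame, and set $Y_\phi=Y_\phi(T)$. These have mean zero. The bounds below hold uniformly for other starting frames.

Let $A$ be a local operator with flux $k$. We have $\partial_b\La_\phi=-\sum\la_x$ and $\partial_a\La_\phi=-\sum\la_x'\,\eb_x$, with $\la_x'-\la_x=O(N^{-5/2})$. So, with an error in $L^2$,
\be\big(A+k'(\rho)\,\partial_a+k(\rho)\,\partial_b\big)\,\La_\phi=\sum\la_x\,V_x+O(N^{-2}).\label{drift}\ee
Here $V_x=A\,h(x)-k(\rho)-k'(\rho)\,\eb_x$ is the translate by $x$ of a local function $V$ of $\e$, and
\[\nu_u(V)=k(u)-k(\rho)-k'(\rho)(u-\rho).\]

Set $\tau=N^{5/4}$. The following is proved in Appendix B.

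\noi{\bf Lemma}. (a) If $V$ is local and $\nu_u(V)=O((u-\rho)^3)$, then for every function $Z$ of $\e$
\[\Big|\E\,Z\sum\la_xV_x\Big|\le C\,N^{-1}\log N\ \big(D(Z)+\|Z\|^2/\tau\big)^{1/2}.\]
(b) For the generators $\LL_\theta+\s S_0$ and $\LL_0+\s S_0$, with $0\le\s\le N^{1/2}$ and $t\le2T$,
\[\E\,Y_\phi(t)^2\le C\,\|\phi\|_2^2\,N^{-2}\,\big((1+\s)\,t+(1+\s)^{-1/2}\,t^{3/2}\big)+O(N^{-1}),\]
where $C$ does not depend on $\phi$.

\noi(c) For the same generators with $\s=\kappa N^{1/2}$,
\[\lim_{\kappa\to0}\,\lim_{N\to\iy}\E\,Y_\phi^2=v_\phi:=\iint\phi(x)\,\phi(y)\,\Big[\chi^{4/3}\,\VV\Big(\frac{x-y}{2\chi^{1/3}}\Big)-\chi\,|x-y|\Big]\,dx\,dy.\]

For TASEP, $Y_\phi$ converges in distribution by (F1). By (\ref{scale}) and (\ref{cov}) the variance of the limit is $v_\phi$.

The first comparison bounds the variance from above.

\noi{\bf Proposition 3}. Let $\psi\ge0$. Under both $P$ and $Q$ the $Y_\psi(t)$ with $t\le2T$ are bounded in $L^2$. Moreover
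\[\limsup_{N\to\iy}\E_P\,Y_\psi^2\le v_\psi=\lim_{N\to\iy}\E_Q\,Y_\psi^2,\]
and under $Q$ the $Y_\psi^2$ are uniformly integrable.

\noi{\bf Proof}. Let $W_s$ be the semigroup of $\LL_\theta+\s S_0$. Run $W$ for time $s$ and then $P$ for time $t-s$, and write $\La_\psi'$ for $\La_\psi$ in the final frame, which does not depend on $s$. We have $\partial_s(W_sP_{t-s})=\s\,W_sS_0P_{t-s}$. Use (\ref{rev}) to reverse the step $W_s$, average over cells, and expand the square of the increment. The two squared terms drop out because the row and column sums are zero, and what is left is
\be\frac d{ds}\,\E\,Y_\psi(t)^2=-2\s\,\big(W_s^*\La_\psi,\ S_0\,P_{t-s}\La_\psi'\big).\label{duh}\ee
Both functions on the right are increasing, by (\ref{dom}). On a cell consisting of one edge $e$ the sum of $f\,s_xg$ equals $-\nabla f(e)\,\nabla g(e)$. So (\ref{duh}) is nonnegative, and the second moment under $P$ is at most that under $W$. The same holds for $Q$, with $\LL_0$ in place of $\LL_\theta$.

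Part (b) of the Lemma with $\s=N^{1/2}$ now gives the boundedness, and part (c) gives $\limsup\E\,Y_\psi^2\le v_\psi$ for both processes. Under $Q$ the limit in distribution has variance $v_\psi$, so by Fatou's lemma the second moments converge to that of the limit. This implies uniform integrability.

\smallskip
The second comparison is with TASEP. Let $\La_\phi^P$ and $\La_\phi^Q$ be $\La_\phi$ in the frames reached at time $T$ by the two processes, and let $\La_\phi$ itself refer to the frame $(0,0)$. Set
\[d_\phi=P_T\,e^{i\La_\phi^P}-Q_T\,e^{i\La_\phi^Q}.\]

\noi{\bf Proposition 4}. Let $|\phi|\le\psi$. Let $f$ be multiplicative with the index of $\La_\phi$, and let $F=\La_\psi+X$, where $X$ is a real function of the initial configuration $\e$. Both may depend on $N$. If $|f|\le1$, $|\nabla f|\le\nabla F$ and $\|X\|\le C$, then
\[|\langle f,d_\phi\rangle|\le C\,\big[\E_P(Y_\psi-X)^2-\E_Q(Y_\psi-X)^2\big]+o(1).\]

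\noi{\bf Proof}. For $0\le s\le T$ and $0\le t\le\tau$, run $P$ for time $s$ and then $Q$ for time $T-s+t$. The transition matrix is $A_{s,t}=P_s\,Q_{T-s+t}$. Let $h$ and $h'$ be the first and last heights, and let $\La'$ refer to the final frame. Define
\[I(s)=\frac1\tau\int_0^\tau\E\,\overline{f(h)}\,e^{i\La_\phi'(h')}\,dt,\qquad J(s)=\frac1\tau\int_0^\tau\E\,\big(\La_\psi'(h')-F(h)\big)^2\,dt.\]
By Proposition 3 the expectation in $J(s)$ is bounded uniformly in $s$ and $t$. By part (b) of the Lemma with $\s=0$, the increments during the extra time $t$ have second moment $O(N^{-1/8})$. So it is enough to show that, uniformly in $s$,
\be|I'(s)|\le C\,J'(s)+o(1/T).\label{IJ}\ee

Set $K=H-\LL_0$. Since $K$ commutes with $Q$,
\be\partial_sA_{s,t}=P_s\,(\LL_\theta-\LL_0)\,Q_{T-s+t}=P_s\,M_\theta\,Q_{T-s+t}+A_{s,t}\,K.\label{split}\ee
As in (\ref{duh}), the first term contributes to $I'$ and $J'$ the averages over $t$ of
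\[\big(P_s^*f,\ M_\theta\,Q_{T-s+t}\,e^{i\La_\phi'}\big)\qquad{\rm and}\qquad-2\,\big(P_s^*F,\ M_\theta\,Q_{T-s+t}\,\La_\psi'\big).\]
Write $\OO=\OO(P_s^*F,\,Q_{T-s+t}\La_\psi')$. By (\ref{dom}) and (\ref{M}) the first has absolute value at most $C\,\OO$ and the second is at least $2\,\OO$.

It remains to show that the second term in (\ref{split}), together with the derivative of the frame, contributes $o(1/T)$. The flux of $K$ is $k(u)=j(u)-u(1-u)$, and the $s$-derivative of the final frame is $(k'(\rho),k(\rho))$. So (\ref{drift}) applies with $A=K$. Since $k''(\rho)=0$, its function $V$ satisfies the hypothesis of part (a) of the Lemma.

The operator $K$ acts directly on the functions of $h'$ in the definitions of $I$ and $J$. Only $O(N)$ of its transitions change $\La'$, each by $O(N^{-3/2})$, so it obeys the chain rule with error $O(N^{-2})$. After conditioning on $h'$, each of the two contributions has the form
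\be\frac1\tau\int_0^\tau\E\,Z_t\sum\la_xV_x\;dt+O(N^{-2}),\label{res}\ee
where for $I$ and $J$ respectively
\[Z_t=i\,e^{i\La_\phi'}\ \overline{A_{s,t}^*f},\qquad Z_t=2\,(\La_\psi'-A_{s,t}^*F).\]
These are functions of $\e$ with $\|Z_t\|\le C$. We claim that
\be\int_0^\tau D(Z_t)\,dt\le C.\label{energy}\ee

Since $D(\La')=O(N^{-2})$, we need only prove this with $Z_t$ replaced by $Q_t^*g$, where $g$ is $A_{s,0}^*f$ or $A_{s,0}^*F$. Let $h_t^*$ be the stationary reversed TASEP. Then $(Q_{\tau-t}^*\,g)(h_t^*)$ is a martingale, and computing its quadratic variation gives
\[\frac12\int_0^\tau D(Q_t^*g)\,dt=\E\,\big|g(h_\tau^*)-(Q_\tau^*g)(h_0^*)\big|^2.\]
The right side can only increase if $Q_\tau^*g$ is replaced by another function. In the first case replace it by zero, which gives the bound $1$. In the second replace it by $\La_\psi'$ at $t=\tau$. By Jensen's inequality the result is at most the expectation in $J(s)$ at $t=\tau$, which is bounded. This proves (\ref{energy}).

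By part (a) of the Lemma and (\ref{energy}), the quantity (\ref{res}) is
\[O(N^{-1}\,\tau^{-1/2}\log N)=O(T^{-1}N^{-1/8}\log N).\]
This gives (\ref{IJ}).

\bc{\bf IV. End of the proof of Theorem 1}\ec

We first show that for $\theta\ge\theta_0$
\be\lim_{N\to\iy}\|d_\phi\|=0.\label{strong}\ee

Suppose $\int\phi_0=\int\phi$, and choose $\psi\ge\max(|\phi|,|\phi_0|)$. Proposition 4 with $f=e^{i\La_{\phi_0}}$ and $X=0$, together with Proposition 3, gives
\be\langle e^{i\La_{\phi_0}},\,d_\phi\rangle\to0.\label{weak}\ee
This holds for all such $\phi$ and $\phi_0$. So if $\int\phi_1=0$, the pair $(\La_{\phi_1}(h_0),Y_\psi)$ has the same limiting characteristic function under $P$ as under $Q$. Let $X_P$ and $X_Q$ be the conditional expectations of $Y_\psi$ under $P$ and $Q$, given the initial configuration. Since $Y_\psi$ is bounded in $L^2$,
\be\langle e^{i\La_{\phi_1}},\,X_P-X_Q\rangle\to0\qquad\mbox{when }\textstyle\int\phi_1=0.\label{weak2}\ee

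By a \textit{polynomial} we mean a linear combination of functions $e^{i\La_\phi}$ of a common index, with coefficients and test functions independent of $N$. Realize the initial configurations on one probability space so that $\hh_T(0,\cdot)\to\bb$ almost surely in the norm $\sup|\cdot|/(1+|y|)$. By (F1), $Q_T\,e^{i\La_\phi^Q}$ converges in $L^2$ to a function of $\bb$. So does $X_Q$, by the uniform integrability in Proposition 3. The exponentials $\exp(i\int\phi\,\bb)$ with a prescribed value of $\int\phi$ span a dense subspace of $L^2$. Hence $Q_T\,e^{i\La_\phi^Q}$ and $X_Q$ can be approximated in norm by polynomials, uniformly for large $N$. From (\ref{weak}) and (\ref{weak2}) we deduce
\be\langle Q_T\,e^{i\La_\phi^Q},\,d_\phi\rangle\to0,\qquad\langle X_Q,\,X_P-X_Q\rangle\to0.\label{orth}\ee

Now use Proposition 4 again, with
\[f=P_T\,e^{i\La_\phi^P},\qquad F=P_T\,\La_\psi^P=\La_\psi+X_P.\]
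Its hypotheses hold by (\ref{dom}) and Proposition 3. The expression in brackets equals
\[\E_PY_\psi^2-\E_QY_\psi^2-2\,\|X_P-X_Q\|^2-2\,\langle X_Q,\,X_P-X_Q\rangle,\]
whose upper limit is at most zero. So $\langle P_T\,e^{i\La_\phi^P},d_\phi\rangle\to0$. Subtracting the first relation in (\ref{orth}) gives (\ref{strong}).

Next we let $\theta$ be complex. On the multiplicative functions of a given index $S$ is selfadjoint. Since $I-e^{S_B}\le-S_B$ we have
\[0\le-\langle f,Sf\rangle\le R\,D(f).\]
By (\ref{dir}), $e^{T\LL_\theta}$ is therefore a contraction throughout the half-plane
\[\Omega=\{\theta:\ {\rm Re}\,\theta>-\delta/R\},\]
which does not depend on $N$ and contains $0$. The frame does not depend on $\theta$, so $d_\phi=d_\phi(\theta)$ is analytic in $\Omega$ with norm at most $2$. The functions $\langle d_\phi(0),d_\phi(\theta)\rangle$ are uniformly bounded in $\Omega$ and tend to zero on $[\theta_0,\iy)$. By Vitali's theorem they tend to zero at $\theta=0$. Thus (\ref{strong}) holds for the original gas. Replacing $N$ by $t^{2/3}N$ shows that it holds also for time $tT$, for any $t>0$.

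Now consider a product $\prod_le^{i\La_{\phi_l}}$ whose factors are evaluated at times $t_lT$, with $0=t_0<t_1<\cdots<t_n$. By (\ref{strong}) and (F1), the conditional expectation of the last factor given the height at time $t_{n-1}T$ is, for large $N$, as close as we please in $L^2$ to a polynomial.\footnote{The frame at time $t_{n-1}T$ is immaterial. Changing $b$ multiplies everything by a constant, changing $a$ by an integer is a symmetry, and changing $a$ by less than one changes $\La_\phi$ by $O(N^{-1/2})$.} The same polynomial approximates the corresponding conditional expectation for the KPZ fixed point started from $\bb$. We multiply by the preceding factor and repeat. Errors are not magnified, since by stationarity both semigroups are contractions on functions of a given index. In the end a single polynomial in the initial height approximates the conditional expectation of the whole product, both for the gas in $L^2(\nu_\rho)$ and for the fixed point in $L^2$ of Brownian motion.

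Truncating this polynomial to have modulus at most one only improves the approximation, and leaves a continuous function of the initial height. By uniform integrability the approximation then holds also in $L^1(\mu_T)$, and in $L^1$ of the law of $\hh_0$, which is absolutely continuous with respect to that of $\bb$. So the joint characteristic functions of the smoothed heights converge to those of the fixed point started from $\hh_0$.

Finally, in equilibrium $\hh_T(t,\cdot)$ is a rescaled random walk. So $\hh_T(t,y)$ is close in probability to its average over a short interval, uniformly in $T$. By uniform integrability the same is true under $\mu_T$, and Theorem 1 follows.

\bc{\bf V. Proofs of Theorem 2 and Corollary 1}\ec

Take $\psi\ge0$ with $\int\psi=1$, and define for $\theta\in\Omega$
\[v_N(\theta)=\E\sum_{h'}e^{T\LL_\theta}(h,h')\,\big(\La_\psi^P(h')-\La_\psi(h)\big)^2.\]
For $\theta\ge0$ this is $\E\,Y_\psi^2$ for the gas $\LL_\theta$. For $\theta\ge\theta_0$ it tends to $v_\psi$, by Proposition 3, (\ref{weak}) and Fatou's lemma. For real $k$ the function
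\[c(k)=\langle e^{ik\La_\psi},\ e^{T\LL_\theta}\,e^{ik\La_\psi^P}\rangle\]
has modulus at most one, and $v_N(\theta)$ is the limit as $k\to0$ of $(2-c(k)-c(-k))/k^2$. So ${\rm Re}\,v_N(\theta)\ge0$ in $\Omega$. Vitali's theorem applied to $1/(1+v_N(\theta))$ shows that $v_N(0)\to v_\psi$.

It follows that $Y_\psi^2$ is uniformly integrable for the original gas. Now $\chi^{2/3}\,\hh_T(1,y)+Y_\psi$ is the sum of a linear function of $\eb(0)$ and a linear function of $\eb(T)$, each with bounded fourth moment. So $\hh_T(1,y)^2$ is uniformly integrable, and its mean tends to $\VV(y)$ by Theorem 1. The convergence is locally uniform because $\E\,|\hh_T(1,y)-\hh_T(1,y')|^2\le2|y-y'|$. This proves Theorem 2.

In Corollary 1 the density of $\mu_T$ is the exponential of an affine function, with convergent coefficients, of two rescaled increments of $h_0$. It is bounded in every $L^p$ with $p<\iy$. Multiply it by the indicator of $\hh_T(1,0)\le s$. Since the Baik-Rains distribution is continuous, the product can be approximated in $L^2$ of the stationary process, uniformly for large $T$, by linear combinations of
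\[\exp\big(i\La_\phi^P(h_T)-i\La_{\phi_0}(h_0)\big),\qquad\textstyle\int\phi=\int\phi_0.\]
By Section IV applied to the reversed gas, the conditional expectations of these given $\e(T)$ are approximated by polynomials of index zero. Changing finitely many sites changes such a polynomial by $O(N^{-1/2})$. Since $\e(T)$ has distribution $\nu_\rho$ in the stationary process, we conclude that under $\mu_T$
\[\P\big(\hh_T(1,0)\le s,\ \mathcal B_L\big)=\rho^L\;\P\big(\hh_T(1,0)\le s\big)+o(1),\]
and similarly for gaps.

Theorem 1 applies with $\hh_0(y)=\bb(y)-\alpha\,\chi^{-2/3}\min(2\chi^{1/3}|y|,1)$. By the variational formula of \cite{MQR}, $\hh(1,0)$ is distributed as $\sup_y\,(\hh_0(y)+\mathcal A_2(y)-y^2)$, where $\mathcal A_2$ is an independent Airy process. As $\alpha\to\iy$ the supremum decreases to $\mathcal A_2(0)$, which has distribution $F_2$.

\bc{\bf Appendix A. Construction of the operator \boldmath$H$}\ec

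Here we prove Proposition 1. We work on $\Z$, with functions of finitely many heights. Let $\pi_xf(h)$ be $f(h^x)$ if $(\e_x,\e_{x+1})=(1,0)$ and $f(h)$ otherwise. With $a_x=\pi_x-I$ we have $\LL_0=\sum a_x$. Clearly $\pi_x^2=\pi_x$. Also $\pi_x\pi_{x+1}\pi_x=\pi_{x+1}\pi_x\pi_{x+1}$, since both sides push the particles in three sites as far right as they can go. Hence
\[a_x^2=-a_x,\qquad a_x\,a_{x+1}\,a_x=a_{x+1}\,a_x\,a_{x+1},\qquad a_xa_y=a_ya_x\ \ {\rm if}\ |x-y|>1.\]

Set $U_x=I+z\,a_x$ and $\TT=U_n\,U_{n-1}\cdots U_{-n}$, and let $\TT_x$ be the same product with $U_x$ replaced by $a_x$. The relations give
\[a_x\,U_{x+1}U_x-U_{x+1}U_x\,a_{x+1}=(1-z)(a_x-a_{x+1})=(1-z)(U_{x+1}\,a_x-a_{x+1}\,U_x).\]
Therefore $a_x\TT-\TT a_{x+1}=(1-z)(\TT_x-\TT_{x+1})$ for $-n\le x<n$. At the ends, $a_n\TT=(1-z)\TT_n$ and $\TT a_{-n}=(1-z)\TT_{-n}$. Summing, we see that $\TT$ commutes with $a_{-n}+\cdots+a_n$. So does the formal power series in $z$
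\[\frac{d\TT}{dz}\,\TT^{-1}=\sum_xU_n\cdots U_{x+1}\ (a_x\,U_x^{-1})\ U_{x+1}^{-1}\cdots U_n^{-1}.\]

Conjugating an operator $X$ by $U_y$ changes it by $z\,[a_y,X]\,U_y^{-1}$. By induction on $i$, the conjugation by $U_{x+i}$ changes the $x$th summand by $O(z^i)$, and the change involves only $a_x,\ldots,a_{x+i}$. Indeed $a_{x+i}$ commutes with everything except what was added at the preceding step. So the coefficient of $z^{k-1}$ is, apart from terms near $n$, a sum of translates of a polynomial without constant term in $k$ consecutive $a_x$. Let $H_k$ be the sum of all the translates. It is a local operator, and letting $n\to\iy$ shows that it commutes with $\LL_0$.\footnote{For example $H_1=\LL_0$ and $H_2=\LL_0+\sum\,[a_{x+1},a_x]$.} The commutator is itself a local operator, all of whose matrix entries vanish, so it is zero also on large rings.

To find the flux of $H_k$, observe that for $0<z<1$ the operator $\TT$ visits the bonds from right to left and makes each possible jump with probability $z$. Let $\hat u=u(1-z)/(1-zu)$, so that $u(1-\hat u)(1-z)=\hat u(1-u)$. This equation says that one step takes two independent sites with densities $(u,\hat u)$ to two independent sites with densities $(\hat u,u)$. Thus if the rightmost site starts with density $\hat u$ and the others with density $u$, the sweep leaves the distribution $\nu_u$ in the interior. The probability of a jump across any given bond is
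\be z\,u\,(1-\hat u)=\sum_{k\ge1}z^k\,u^k(1-u).\label{sweep}\ee

If $f$ is a local function of $\e$, each coefficient in $\TT f$ and $\TT^{-1}f$ is a local function, the same for all large $n$. So to any order in $z$ we have $\nu_u(\TT f)=\nu_u(f)$, and $(d\TT/dz)f$ has mean zero. Applying this to $\TT^{-1}f$ gives $\nu_u(H_kf)=0$. Next, $\TT^{-1}h(0)-h(0)$ is to any order a local function of $\e$. So the mean of $(d\TT/dz)\,\TT^{-1}h(0)$ is that of $(d\TT/dz)\,h(0)$, which is the derivative of (\ref{sweep}). Hence $H_k$ has flux $k\,u^k(1-u)$. These span the polynomials vanishing at $0$ and $1$, and we let $H$ be the finite linear combination of the $H_k$ with flux $j$.

Now let $A=\sum A_x$ be any local operator with $\nu_\rho(Af)=0$ for all local functions $f$ of $\e$, the $A_x$ being translates of $A_0$. The local function $A_0^*1$ has mean zero. Expand it in the orthogonal products $\eb_E=\prod_{x\in E}\eb_x$. Taking $f=\eb_E$ shows that its coefficients on the translates of any set $E$ sum to zero. Therefore
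\be A_x^*1=w_{x+1}-w_x,\label{cob}\ee
where the $w_x$ are the translates of a local function $w$.

Any transition changes $\sum h(y)$ and $\sum y\,\e_y$ by the same amount. So the flux of $A$ is
\[\nu_u\Big(A_0\sum_yy\,\e_y\Big)=\sum_yy\;{\rm Cov}_{\nu_u}(w_1-w_0,\,\e_y)=\sum_y{\rm Cov}_{\nu_u}(w,\e_y)=u(1-u)\,\frac d{du}\,\nu_u(w).\]
For $A=\LL-H$ the flux is zero, and after subtracting a constant we may assume $\nu_u(w)=0$ for all $u$. Then $w_x$ has mean zero on each cell of a window containing its support. Let $\Pi_x$ be the operator of averaging over these cells, and set $\Gamma_x=w_x\,(\Pi_x-I)$. We have $\Gamma_x1=0$ and $\Gamma_x^*1=-w_x$. The operators
\[A_x+\Gamma_{x+1}-\Gamma_x\]
sum to $\LL-H$, and by (\ref{cob}) they have zero row and column sums. With $R$ large enough they are the $M_B$ of Proposition 1.

\bc{\bf Appendix B. Proof of the Lemma}\ec

Let $V=\sum c_E\,\eb_E$ be a local function for which
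\[\nu_u(V)=\sum c_E\,(u-\rho)^{|E|}=O((u-\rho)^m),\qquad m=2\ {\rm or}\ 3.\]
Take nested intervals containing its support, and let $V^\ell$ be the average of $V$ over all permutations of the interval of length $\ell$. The average of $\eb_E$ depends only on $|E|$ and has norm $O(\ell^{-|E|/2})$. So $\|V^\ell\|\le C\ell^{-m/2}$. Since translates more than $\ell$ apart are orthogonal,
\be\Big\|\sum\la_xV_x^\ell\Big\|\le C\,|\la|\,\ell^{(1-m)/2}.\label{B1}\ee

Denote by $\|X\|_{-1}$ the best constant in $|\E\,ZX|\le\|X\|_{-1}\,D(Z)^{1/2}$. If $\ell\le\ell'\le2\ell$ then $V^\ell-V^{\ell'}$ has mean zero on each cell of the longer interval. Symmetric exclusion on that interval has spectral gap at least $\delta/\ell^2$. So $|\E\,Z(V^\ell-V^{\ell'})|$ is at most $C\ell^{1-m/2}$ times the square root of the part of $D(Z)$ coming from the interval. Summing over translates and using the Schwarz inequality gives the bound $C|\la|\,\ell^{(3-m)/2}D(Z)^{1/2}$. The same applies to the difference between $V$ and its first average. Summing over dyadic lengths,
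\be\Big\|\sum\la_x\,(V_x-V_x^\ell)\Big\|_{-1}\le\begin{cases}C\,|\la|\,\ell^{1/2}&m=2,\\ C\,|\la|\,\log\ell&m=3.\end{cases}\label{B2}\ee
Part (a) is (\ref{B1}) and (\ref{B2}) with $m=3$ and $\ell=\lceil\tau^{1/2}\rceil$.

For part (b), Dynkin's formula and (\ref{drift}) give
\be Y_\phi(t)=\mathcal M_t+\s\int_0^t\sum\la_x\,(\e_x-\e_{x+1})\,ds+\int_0^t\sum\la_xV_x\,ds+O(t\,N^{-2}).\label{dyn}\ee
Here $\nu_u(V)=-(u-\rho)^2+O((u-\rho)^3)$, and $\mathcal M_t$ is a martingale with variance at most $C(1+\s)\,t\,|\la|^2$. The Dirichlet form of the process is at least $\delta(1+\s)D$. So the Kipnis-Varadhan inequality for stationary processes \cite{CLO} reads
\be\E\,\Big|\int_0^tX_s(\e(s))\,ds\Big|^2\le\frac C{1+\s}\int_0^t\|X_s\|_{-1}^2\,ds.\label{KV}\ee
Since $\|\sum\la_x(\e_x-\e_{x+1})\|_{-1}\le|\la|$, the second term in (\ref{dyn}) satisfies the same bound as the martingale. By (\ref{B1}), (\ref{B2}) and (\ref{KV}), the third has second moment at most
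\[C\,|\la|^2\,\Big(\frac{t\,\ell}{1+\s}+\frac{t^2}\ell\Big).\]
Taking $\ell$ of order $((1+\s)t)^{1/2}$ makes this $C|\la|^2(1+\s)^{-1/2}\,t^{3/2}$. If that $\ell$ is shorter than the support of $V$, the trivial bound $C|\la|^2t^2$ gives the same result. This proves (b).

For part (c) let $\HH$ be the Cole-Hopf solution of
\[\partial_t\HH=\kappa\,\partial_y^2\HH-(\partial_y\HH)^2+\sqrt{2\kappa\chi}\;\zeta,\]
where $\zeta$ is space-time white noise, started from Brownian motion of variance $\chi|y|$. We use two known results.

\noi{\bf (F2)} Uniqueness of energy solutions \cite{GP}. Let $U_t$, $0\le t\le1$, be a continuous distribution-valued process, with each $U_t$ a white noise of variance $\chi$. Let $U_t^\epsilon(y)$ be its average over $[y,y+\epsilon]$. Suppose that for each Schwartz function $\phi$ the limit
\[\mathcal N_t(\phi)=\lim_{\epsilon\to0}\int_0^t\!\!\int\phi'(y)\,U_s^\epsilon(y)^2\,dy\,ds\]
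exists in $L^2$ and has zero quadratic variation, and that
\[U_t(\phi)-U_0(\phi)-\kappa\int_0^tU_s(\phi'')\,ds-\mathcal N_t(\phi)\]
is a continuous martingale with quadratic variation $2\kappa\chi\,\|\phi'\|_2^2\,t$. Suppose the same holds for $U_{1-t}$ with the sign of the nonlinear term reversed. Then $U$ has the law of $\partial_y\HH$.

\noi{\bf (F3)} Let $\HH^\circ$ be the Cole-Hopf solution of $\partial_t\HH^\circ=\frac12\partial_y^2\HH^\circ+\frac12(\partial_y\HH^\circ)^2+\zeta$, started from standard Brownian motion. As $t\to\iy$,
\[(t/2)^{-1/3}\,\big(\HH^\circ(t,\,2y\,(t/2)^{2/3})+t/24\big)\]
converges to the Baik-Rains distribution with parameter $y$ \cite{BCFV}. Its moments stay bounded. For $y=0$ this follows from the tail bounds of \cite{CG}, and it extends to bounded $y$ because the spatial increments are Brownian.

\smallskip
Fix $\kappa\le1$, take $\s=\kappa N^{1/2}$, and return to $\Z$, where the estimates above hold also for Schwartz $\phi$. Let $U_t^N(\phi)$ be $-\La_{\phi'}$ at time $tT$. For each $t$ it tends to white noise of variance $\chi$, with bounded moments. Consider the terms of (\ref{dyn}), with $-\phi'$ in place of $\phi$ and $tT$ in place of $t$.

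The martingale has jumps $O(N^{-3/2})$, and its quadratic variation tends to $2\kappa\chi\|\phi'\|_2^2\,t$, since only $\s S_0$ contributes in the limit. Summation by parts shows that the second term is $\kappa\int_0^tU_s^N(\phi'')\,ds+o(1)$. The increment of the third over $[s,t]$ has second moment at most $C|t-s|^{3/2}$, by the proof of (b). By the criteria of Kolmogorov and Mitoma $U^N$ is tight, and any limit of the third term has zero quadratic variation.

To identify that limit take $\ell=\lceil\epsilon N\rceil$. By (\ref{B2}) and (\ref{KV}), replacing $V$ by $V^\ell$ causes an error of second moment $O(\epsilon)$. Using $\eb_x^2=\chi+(1-2\rho)\,\eb_x$ we find
\[V^\ell=-\Big(\frac1\ell\sum\eb_x\Big)^2+\frac\chi\ell+O(\ell^{-3/2}),\]
where the sum is over the interval and the error has mean zero and is measured in $L^2$. As in (\ref{B1}), this error contributes a second moment $O(T^2|\la|^2\ell^{-2})=o(1)$. The main term tends to the integral in (F2). So the limit of the third term is $\mathcal N_t(\phi)$. The reversed process is of the same type with flux $-j$. By (F2), $U^N$ converges in distribution to $\partial_y\HH$.

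If $\int\phi=0$ then $Y_\phi$ is a difference of two values of $U^N$, and so
\be\lim_{N\to\iy}\E\,Y_\phi^2=\Var\int\phi(y)\,\big(\HH(1,y)-\HH(0,y)\big)\,dy.\label{kpzvar}\ee
For general $\phi$ apply this to $\phi-\phi_n$, where $\phi_n(y)=\phi(y/n)/n$. By (b), $\limsup_N\E\,Y_{\phi_n}^2=O(1/n)$. The right side of (\ref{kpzvar}) for $\phi_n$ also tends to zero, by the mean ergodic theorem: $\HH(1,y)-\HH(0,y)$ is a translation-covariant function of two white noises, and so is stationary and ergodic in $y$. Hence (\ref{kpzvar}) holds for all $\phi$.

By (\ref{cov}) the right side of (\ref{kpzvar}) equals
\[\iint\phi(x)\,\phi(y)\,\big[\Var\,\HH(1,x-y)-\chi\,|x-y|\big]\,dx\,dy.\]
By scaling, $\HH(1,x)$ is distributed as $-\kappa\,\HH^\circ(2\chi^2/\kappa^3,\ \chi x/\kappa^2)$. So (F3) shows that as $\kappa\to0$ its variance tends to $\chi^{4/3}\,\VV(x/(2\chi^{1/3}))$, boundedly for bounded $x$. This proves (c).

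\begin{thebibliography}{99}

\bibitem{A} A.~Aggarwal, \textit{Current fluctuations of the stationary ASEP and six-vertex model}, Duke Math.\ J. {\bf 167} (2018), 269--384.

\bibitem{ACH} A.~Aggarwal, I.~Corwin and M.~Hegde, \textit{KPZ fixed point convergence of the ASEP and stochastic six-vertex models}, arXiv:2412.18117.

\bibitem{BR} J.~Baik and E.~M.~Rains, \textit{Limiting distributions for a polynuclear growth model with external sources}, J.\ Stat.\ Phys. {\bf 100} (2000), 523--541.

\bibitem{BKS} H.~van Beijeren, R.~Kutner and H.~Spohn, \textit{Excess noise for driven diffusive systems}, Phys.\ Rev.\ Lett. {\bf 54} (1985), 2026--2029.

\bibitem{BCFV} A.~Borodin, I.~Corwin, P.~L.~Ferrari and B.~Vet\H o, \textit{Height fluctuations for the stationary KPZ equation}, Math.\ Phys.\ Anal.\ Geom. {\bf 18} (2015), 20; correction, {\bf 24} (2021), 15.

\bibitem{CLO} C.-C.~Chang, C.~Landim and S.~Olla, \textit{Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$}, Probab.\ Theory Relat.\ Fields {\bf 119} (2001), 381--409.

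\bibitem{CG} I.~Corwin and P.~Ghosal, \textit{KPZ equation tails for general initial data}, Electron.\ J.\ Probab. {\bf 25} (2020), no.~66.

\bibitem{DZ} D.~Dauvergne and L.~Zhang, \textit{Characterization of the directed landscape from the KPZ fixed point}, arXiv:2412.13032.

\bibitem{FS} P.~L.~Ferrari and H.~Spohn, \textit{Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process}, Commun.\ Math.\ Phys. {\bf 265} (2006), 1--44.

\bibitem{FK} S.~Fomin and A.~N.~Kirillov, \textit{Grothendieck polynomials and the Yang-Baxter equation}, in Formal Power Series and Algebraic Combinatorics, DIMACS, 1994, 183--190.

\bibitem{GM} O.~Golinelli and K.~Mallick, \textit{Family of commuting operators for the totally asymmetric exclusion process}, J.\ Phys.\ A {\bf 40} (2007), 5795--5812.

\bibitem{GJ} P.~Gon\c calves and M.~Jara, \textit{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch.\ Ration.\ Mech.\ Anal. {\bf 212} (2014), 597--644.

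\bibitem{GP} M.~Gubinelli and N.~Perkowski, \textit{Energy solutions of KPZ are unique}, J.\ Amer.\ Math.\ Soc. {\bf 31} (2018), 427--471.

\bibitem{KMH} J.~Krug, P.~Meakin and T.~Halpin-Healy, \textit{Amplitude universality for driven interfaces and directed polymers in random media}, Phys.\ Rev.\ A {\bf 45} (1992), 638--653.

\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik, \textit{The KPZ fixed point}, Acta Math. {\bf 227} (2021), 115--203.

\bibitem{N} C.~M.~Newman, \textit{Normal fluctuations and the FKG inequalities}, Commun.\ Math.\ Phys. {\bf 74} (1980), 119--128.

\bibitem{PS} M.~Pr\"ahofer and H.~Spohn, \textit{Exact scaling functions for one-dimensional stationary KPZ growth}, J.\ Stat.\ Phys. {\bf 115} (2004), 255--279.

\bibitem{QS} J.~Quastel and S.~Sarkar, \textit{Convergence of exclusion processes and the KPZ equation to the KPZ fixed point}, J.\ Amer.\ Math.\ Soc. {\bf 36} (2023), 251--289.

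\bibitem{QV1} J.~Quastel and B.~Valk\'o, \textit{$t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$}, Commun.\ Math.\ Phys. {\bf 273} (2007), 379--394.

\bibitem{QV2} J.~Quastel and B.~Valk\'o, \textit{Diffusivity of lattice gases}, Arch.\ Ration.\ Mech.\ Anal. {\bf 210} (2013), 269--320.

\bibitem{Sp} F.~Spitzer, \textit{Interaction of Markov processes}, Adv.\ Math. {\bf 5} (1970), 246--290.

\bibitem{tw1} C.~A.~Tracy and H.~Widom, \textit{Asymptotics in ASEP with step initial condition}, Commun.\ Math.\ Phys. {\bf 290} (2009), 129--154.

\bibitem{tw2} C.~A.~Tracy and H.~Widom, \textit{Blocks and gaps in the asymmetric simple exclusion process: Asymptotics}, J.\ Math.\ Phys. {\bf 59} (2018), 091401.

\end{thebibliography}
\end{document}
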